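\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Linearity without homogeneity]{Linearity of solutions to elliptic equations with at most one negative Hessian eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\textbf{Introduction}}

In this note we show that the linearity theorem of Han, Nadirashvili and Yuan holds without homogeneity, and in every dimension, provided the Hessian of the solution has at most one negative eigenvalue. The equations in question are
\begin{equation}
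\sum_{i,j=1}^{n}a_{ij}(x)D_{ij}u=0,\qquad \lambda I\leq(a_{ij}(x))\leq\lambda^{-1}I, \label{ND}
\end{equation}
with measurable coefficients, $0<\lambda\leq1$ and $n\geq2$. For $n=3$, Safonov \cite{S} found such equations with homogeneous solutions of any prescribed order in $(0,1)$. Answering a question of his, Han, Nadirashvili and Yuan \cite{HNY} proved that a strong solution in $W^{2,2}_{loc}(\R^3)$ which is homogeneous of order one is linear. Guan, Wang and Zhang \cite{GWZ} gave another proof. For $C^2$ solutions, G\'alvez and Mira \cite{GM} weakened uniform ellipticity to local integrability of the ellipticity ratio on a suitable part of the sphere; some condition of this kind is necessary by an example of Martinez-Maure \cite{MM}. Each of these proofs uses homogeneity to pass to an equation in two variables. Mooney \cite[Remark 2.1]{M} asked whether a bounded gradient alone forces linearity in $\R^3$, and Caneti \cite{C} showed that it does not. In $\R^3$ there is not even an interior $W^{1,1}$ estimate for (\ref{ND}), by the work of Le, Sun and Tran \cite{LST}.

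The Hessian of a homogeneous order one solution in $\R^3$ has a zero eigenvalue, and by (\ref{ND}) the other two are not both negative. So at most one eigenvalue is negative. This property and a growth bound turn out to be all that is needed.

Let $\mu_1(M)\leq\dots\leq\mu_n(M)$ be the eigenvalues of a symmetric matrix $M$. Let $\M^+(M)$ and $\M^-(M)$ be the maximum and the minimum of $\operatorname{tr}(AM)$ over $\lambda I\leq A\leq\lambda^{-1}I$. Unless stated otherwise, differential inequalities for a continuous function $u$ are meant in the viscosity sense. Thus $F(D^2u)\geq0$ means that $F(D^2\varphi(x))\geq0$ whenever $\varphi\in C^2$ touches $u$ from above at $x$. We call $u$ a \emph{subsolution} if $\M^+(D^2u)\geq0$, a \emph{supersolution} if $-u$ is a subsolution, and a \emph{solution} if it is both. Our hypothesis on the Hessian is
\begin{equation}
\mu_2(D^2u)+\varepsilon\mu_n(D^2u)\geq0. \label{ind}
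\end{equation}
For $\varepsilon=0$ it says that at most one eigenvalue is negative, and it becomes weaker as $\varepsilon$ increases. By the Bony--Lions maximum principle \cite{Li}, strong solutions to (\ref{ND}) in $W^{2,n}_{loc}$ are solutions in the above sense, and for them it is enough to have (\ref{ind}) almost everywhere.

\begin{theorem}\label{main}
There are $\alpha,\varepsilon\in(0,1)$ and $C$, depending only on $n$ and $\lambda$, with the following properties.

(1) Any solution in $\R^n$ which satisfies (\ref{ind}) and is $o(|x|^{1+\alpha})$ at infinity is an affine function.

(2) If $u$ is a bounded solution in $B_1$ and $\mu_2(D^2u)+\varepsilon\mu_n(D^2u)\geq-L$ for a constant $L\geq0$, then $u\in C^{1,\alpha}(B_{1/2})$ and
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\leq C\left(\|u\|_{L^\infty(B_1)}+L\right).
\]
\end{theorem}

For $n=2$ every solution satisfies (\ref{ind}), and (2) is the classical estimate of Morrey and Nirenberg (cf. \cite[Theorem 12.4]{GT}). For $n=3$, a nonzero Hessian satisfying (\ref{ND}) has $\mu_1<0<\mu_3$, so $\mu_2\geq0$ is the same as $\det D^2u\leq0$. Applying Theorem \ref{main} to $u$ or $-u$, we obtain a positive answer to Mooney's question under a sign condition.

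\begin{corollary}\label{det}
Let $u\in W^{2,3}_{loc}(\R^3)$ be a strong solution to (\ref{ND}) which is $o(|x|^{1+\alpha})$ at infinity. If $\det D^2u$ does not change sign, then $u$ is affine.
\end{corollary}

For $n\geq3$ the origin may be left out in Theorem \ref{main}(1) and Corollary \ref{det} if $u=O(|x|)$ there, see Lemma \ref{remove}. This covers, for instance, functions with $u(2x)=2u(x)$. It also leads to the following extension of \cite[Theorem 1.1]{HNY}.

\begin{corollary}\label{hom}
Let $n\geq3$, and let $u$ be homogeneous of order one and a solution in $\R^n\setminus\{0\}$. If $n\geq4$, assume also (\ref{ind}) in $\R^n\setminus\{0\}$, with $\varepsilon$ as in Theorem \ref{main}. Then $u$ is linear. The same is true for strong solutions to (\ref{ND}) in $W^{2,n-1}_{loc}(\R^n\setminus\{0\})$, with (\ref{ind}) understood almost everywhere.
\end{corollary}

Two negative eigenvalues cannot be allowed. Take the function
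\[
u=(x_1^2+x_2^2-x_3^2-x_4^2)/|x|
\]
from \cite{HNY}. On $\Sp^3$ its Hessian has the eigenvalues $0$, $-3u$, $2-u$ and $-2-u$, of which at most two are negative. For small $\lambda$ it is a solution away from the origin, hence in $\R^4$ by Lemma \ref{remove}.

One might still hope that $\varepsilon$ can be taken independent of $\lambda$. One might also hope that, for each fixed $\lambda$, the theorem of \cite{HNY} persists for orders of homogeneity close to one. Both statements are false.

\begin{theorem}\label{example}
For every $\varepsilon>0$ there are $\lambda,\delta_0>0$ such that, for every $\beta$ with $0<|\beta-1|<\delta_0$, there is a nonzero homogeneous order $\beta$ solution in $\R^3$ which satisfies (\ref{ind}). It belongs to $W^{2,2}_{loc}(\R^3)$ and is a strong solution to an equation (\ref{ND}) with this $\lambda$.
\end{theorem}

Thus in $\R^3$ the condition (\ref{ind}) forces entire solutions of at most linear growth to be affine for all $\lambda$ if and only if $\varepsilon=0$. The constants $\alpha$ and $\varepsilon$ in Theorem \ref{main} come from compactness, and we do not determine their best values.

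The proof of Theorem \ref{main} starts from a one-dimensional picture. Suppose $u-\sigma x_n$ has a nondegenerate local maximum along each vertical line in some region. The vertical direction uses up the only negative eigenvalue, so the height of the maximum is a convex function of the other variables. A convex function minus a solution is a subsolution. Hence
\[
w(x)=\sup_{t\geq0}\left[u(x+te)-u(x)-\sigma t\right],
\]
which measures the failure of $D_eu\leq\sigma$, is a subsolution. It serves in place of the equation for $D_eu$ that is available in the plane. An iteration in $\sigma$ gives a Lipschitz estimate. For an entire Lipschitz solution, the functions $w$ then show that the convex hull of the gradient image of a suitable blow-down has a vertex, and the Harnack inequality rules this out unless the hull is a point. This is carried out in Section 2.

Several of the ingredients have a history. Hessians with at most one negative eigenvalue appear in the work of Lewy \cite{Le} and of Gleason and Wolff \cite{GW} on the Hessian determinant of harmonic functions. The supporting planes of the gradient image were used by Alexandrov \cite{A} and in \cite{HNY}. Chords of almost maximal slope occur in \cite{GM}, following an idea of Pogorelov, and related comparisons in Savin's work \cite{Sv}; there they are combined with plane topology, which we do not use. On each line, $w$ is the function in F. Riesz's rising sun lemma. The iteration in $\sigma$ is modeled on De Giorgi's, and the last step of Section 2 is Caffarelli's perturbation method \cite{CC}. In Theorem \ref{example}, as in Safonov's example, the radial second derivative supplies a missing sign of the Hessian. That theorem and Corollary \ref{hom} are proved in Section 3.

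\section{\textbf{Proof of the Main Theorem}}

In this section constants depend only on $n$ and $\lambda$ unless we say otherwise. We use the stability of viscosity inequalities under locally uniform limits, the Harnack inequality and the interior H\"older estimate for solutions \cite[Theorem 4.3 and Proposition 4.10]{CC}, and the following facts \cite[Theorems 4.8 and 3.2]{CC}.

(a) If $w\geq0$ is a subsolution in $B_{2r}$, then $\sup_{B_r}w\leq Cr^{-n}\int_{B_{2r}}w$.

(b) If $v\geq0$ is a supersolution in $B_{2r}$, then $(r^{-n}\int_{B_r}v^q)^{1/q}\leq C\inf_{B_r}v$, where $q=q(n,\lambda)>0$.

(c) Let $\psi$ be continuous in $B_{2r}$ and nonnegative outside $B_r$, with $\M^-(D^2\psi)\leq A$ for a constant $A>0$. Let $\Gamma$ be the set of points of $B_r$ where $\psi$ is touched by an affine function lying below $\psi$ in all of $B_{2r}$. Then $-\inf\psi\leq CAr|\Gamma|^{1/n}$.

Let $\A(\Omega)$ be the set of solutions in $\Omega$ with $\mu_2(D^2u)\geq0$. This class is preserved by rigid motions, dilations, multiplication by positive numbers, addition of affine functions, and locally uniform limits.

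\begin{lemma}\label{sun}
Let $u\in\A(\Omega)$, $\sigma\in\R$ and $T>0$. Let $U$ be open and let $E\subset\Sp^{n-1}$ be compact and nonempty. Suppose that $\overline{B_T(x)}\subset\Omega$ and $u(x+Te)-u(x)\leq\sigma T$ for all $x\in U$ and $e\in E$. Then
\[
w(x)=\max\left\{u(x+te)-u(x)-\sigma t:\ e\in E,\ 0\leq t\leq T\right\}
\]
is a nonnegative subsolution in $U$.
\end{lemma}

\begin{proof}
Clearly $w$ is continuous and nonnegative. Let $\varphi$ touch $w$ from above at a point of $U$, which we take as the origin. If $w(0)=0$, then $\varphi$ has a local minimum at $0$, and $\M^+(D^2\varphi(0))\geq0$. So let $w(0)>0$. The maximum is attained at some $(e,t_0)$ with $0<t_0<T$, and we may assume $e=e_n$.

Write $x=(y,x_n)$ and $v=u-\sigma x_n$. The value $v(0,t_0)=u(0)+w(0)$ is larger than $v(0,0)$ and $v(0,T)$. By continuity there are $0<a<t_0<b<T$, $\gamma>0$ and a ball $B'\subset\R^{n-1}$ centered at $0$ such that $B'\times[a,b]\subset\Omega$ and
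\begin{equation}
v(y,t_0)\geq\max\{v(y,a),v(y,b)\}+\gamma\quad\text{for }y\in B'. \label{hump}
\end{equation}

\textbf{Claim.} $V(y)=\max_{a\leq t\leq b}v(y,t)$ is convex in $B'$.

It is enough to prove this for $V_\eta(y)=\max_{a\leq t\leq b}[v(y,t)+\eta t^2]$, where $0<\eta<\gamma/b^2$, and to let $\eta\to0$. Suppose $\psi\in C^2$ touches $V_\eta$ from above at $\bar y$. By (\ref{hump}) the maximum defining $V_\eta(\bar y)$ is attained at some $\bar t\in(a,b)$. Then $\psi(y)-\eta t^2+\sigma t$ touches $u$ from above at $(\bar y,\bar t)$. Its Hessian is block diagonal with blocks $D^2\psi(\bar y)$ and $-2\eta$, and it has at most one negative eigenvalue. Therefore $D^2\psi(\bar y)\geq0$.

If $V_\eta$ were not convex, there would be a closed segment in $B'$ and a strictly concave quadratic function $Q$ on it such that $V_\eta-Q$ attains its maximum over the segment at neither endpoint. Extend $Q$ to be constant in the directions orthogonal to the segment, and let $d$ be the distance to the line containing it. For large $N$, the function $V_\eta-Q-Nd^2$ has an interior maximum in a thin closed cylinder around the segment. This gives a $\psi$ whose Hessian has a negative direction, a contradiction. The claim is proved.

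Let $\ell$ be an affine function with $\ell\leq V$ in $B'$ and $\ell(0)=V(0)=u(0)+w(0)$. For $x$ near $0$ and $t\in[a,b]$ we have $t-x_n\in[0,T]$, so $w(x)\geq v(y,t)-v(x)$. Hence
\[
\varphi(x)\geq w(x)\geq \ell(y)+\sigma x_n-u(x)
\]
near $0$, with equality at $0$. So $\varphi-\ell-\sigma x_n$ touches the subsolution $-u$ from above at $0$, and $\M^+(D^2\varphi(0))\geq0$.
\end{proof}

\begin{lemma}\label{lip}
Any bounded $u\in\A(B_1)$ is Lipschitz in $B_{1/2}$, with constant at most $C\osc_{B_1}u$.
\end{lemma}

\begin{proof}
We may assume $\osc_{B_1}u=m_0$, where $m_0\in(0,1/4]$ will be fixed below. For $1\leq\sigma\leq2$ and $x\in B_{3/4}$ let
\[
w_\sigma(x)=\max_{|z|\leq1/4}\left[u(x+z)-u(x)-\sigma|z|\right].
\]
By Lemma \ref{sun} with $E=\Sp^{n-1}$, these are subsolutions. They are nonincreasing in $\sigma$, and $0\leq w_\sigma\leq m_0$.

\textbf{Claim.} There is $\theta=\theta(n,\lambda)\in(0,1)$ with the following property. Let $1\leq\sigma<\sigma+\tau\leq2$, $1/2\leq r\leq3/4$, $m>0$ and $s=64m/\tau^2\leq1/8$. If $w_\sigma\leq m$ in $B_r$, then $w_{\sigma+\tau}\leq\theta m$ in $B_{r-2s}$.

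The assumption says that
\begin{equation}
u(x+z)-u(x)\leq\sigma|z|+m\quad\text{for }x\in B_r,\ |z|\leq1/4. \label{almost}
\end{equation}
Fix $x_0\in B_{r-2s}$, and consider in $B_{2s}(x_0)$ the function
\[
\psi(x)=u(x_0)-u(x)+\frac{4}{s}|x-x_0|^2-s.
\]
Since $\sigma\leq2$ and $m\leq s$, (\ref{almost}) gives $\psi\geq0$ outside $B_s(x_0)$. Also $\psi(x_0)=-s$ and $\M^-(D^2\psi)\leq C/s$. By (c), the contact set $\Gamma\subset B_s(x_0)$ has $|\Gamma|\geq cs^n$ with $c>0$.

We show that $w_{\sigma+\tau}=0$ on $\Gamma$. For $x\in\Gamma$ there is $p\in\R^n$ with
\begin{equation}
u(x+z)-u(x)\leq p\cdot z+\frac4s|z|^2\quad\text{for }|z|\leq s. \label{parab}
\end{equation}
Set $d=4m/\tau$, so that $d\leq s$ and $m/d=4d/s=\tau/4$. If $p\neq0$, take $z=-dp/|p|$ in (\ref{parab}) and apply (\ref{almost}) at the point $x+z\in B_r$. We find
\[
|p|d\leq u(x)-u(x+z)+\frac{4d^2}{s}\leq\sigma d+m+\frac{4d^2}{s},
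\]
that is, $|p|\leq\sigma+\tau/2$. Now $u(x+z)-u(x)\leq(\sigma+\tau)|z|$ follows from (\ref{parab}) when $|z|\leq d$, and from (\ref{almost}) when $d\leq|z|\leq1/4$. Hence $w_{\sigma+\tau}(x)=0$.

The function $m-w_{\sigma+\tau}$ is a nonnegative supersolution in $B_{2s}(x_0)$ which equals $m$ on $\Gamma$. By (b), its value at $x_0$ is at least a fixed positive multiple of $m$. The claim is proved.

For $k\geq0$ set
\[
\sigma_k=2-\frac1{k+1},\qquad\tau_k=\sigma_{k+1}-\sigma_k=\frac1{(k+1)(k+2)},\qquad s_k=\frac{64\,\theta^km_0}{\tau_k^2}.
\]
Fix $m_0$ so small that $\sum s_k\leq1/8$. By induction, $w_{\sigma_k}\leq\theta^km_0$ in the ball of radius $3/4-2\sum_{j<k}s_j\geq1/2$. Therefore $w_2=0$ in $B_{1/2}$, and $u$ is Lipschitz there with constant $2$.
\end{proof}

We record a consequence. Suppose $u_k\in\A(\R^n)$ and $u_k\to v$ locally uniformly. Let $v$ and all the $u_k$ be differentiable at $x$, and let $\ell$ be the tangent affine function of $v$ at $x$. Lemma \ref{lip}, applied to $u_k-\ell$ in $B_r(x)$, gives
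\[
\limsup_{k\to\infty}|\nabla u_k(x)-\nabla v(x)|\leq\frac Cr\osc_{B_r(x)}(v-\ell).
\]
The right side tends to $0$ with $r$. Thus
\begin{equation}
\nabla u_k\to\nabla v\quad\text{almost everywhere.} \label{ae}
\end{equation}

\begin{lemma}\label{cone}
Let $e\in\Sp^{n-1}$ and $0<\kappa<1$. Suppose $g\in\A(\R^n)$ is nondecreasing in every direction $z$ with $|z-e|\leq\kappa$. If $D_eg=0$ on a set of positive measure, then $g$ is constant.
\end{lemma}

\begin{proof}
Here constants may depend on $\kappa$. We may assume that $0$ is a density point of $\{D_eg=0\}$. Let $\omega(r)=\osc_{B_r}g$ and $T=2/\kappa$. By monotonicity,
\begin{equation}
g(x-Tre)\leq g(y)\leq g(x+Tre)\quad\text{whenever }|x-y|\leq2r. \label{mono}
\end{equation}
The solution $g-g(-re)$ is nonnegative in the open cone $\{-re+tz:t>0,\ |z-e|<\kappa\}$, which contains $0$ and $Tre$. The Harnack inequality gives
\[
g(Tre)-g(-re)\leq C\left(g(0)-g(-re)\right)\leq C\omega(r).
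\]
In the same way $g(re)-g(-Tre)\leq C\omega(r)$. Add these inequalities, and use $g(-re)\leq g(re)$ and (\ref{mono}) with $x=0$. We get
\begin{equation}
\omega(2r)\leq C\omega(r)\quad\text{for all }r>0. \label{doub}
\end{equation}

Next, (\ref{mono}) gives $\omega(r)\leq\int_{-Tr}^{Tr}D_eg(x+te)\,dt$ for $x\in B_r\cap e^\perp$. We integrate in $x$. By Lemma \ref{lip} and (\ref{doub}) we have $|\nabla g|\leq C\omega(r)/r$ in $B_{(T+1)r}$, and so
\[
\omega(r)\leq Cr^{1-n}\int_{B_{(T+1)r}}D_eg\leq C\,\frac{|\{D_eg\neq0\}\cap B_{(T+1)r}|}{r^n}\,\omega(r).
\]
The last quotient tends to $0$ with $r$. Hence $\omega(r)=0$ for small $r$, and then for all $r$ by (\ref{doub}).
\end{proof}

\begin{lemma}\label{liou}
Any $u\in\A(\R^n)$ with bounded gradient is affine.
\end{lemma}

\begin{proof}
Suppose not. We may assume $u(0)=0$ and $|\nabla u|\leq1$. For a function $v$ and $R>0$ write $v_R(x)=v(Rx)/R$.

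\textbf{Step 1.} We replace $u$ by a suitable blow-down. The locally uniform limits of sequences $u_{R_k}$, $R_k\to\infty$, form a nonempty compact subset of $\A(\R^n)$ which is invariant under all the maps $v\mapsto v_R$. It contains no linear function $\ell$, since otherwise Lemma \ref{lip}, applied to $u-\ell$ in $B_{R_k}$, would give $u=\ell$. By Zorn's lemma it contains a minimal nonempty compact invariant set $X$. From now on $u$ denotes an element of $X$. By minimality, $X$ is the closure of $\{u_R:R>0\}$.

Let $K$ be the closed convex hull of the values of $\nabla u$ at the points of differentiability, and let $h(z)=\max_{p\in K}p\cdot z$. Then
\begin{equation}
v(x+z)-v(x)\leq h(z)\quad\text{for all }v\in X\text{ and }x,z\in\R^n. \label{supp}
\end{equation}
In particular $u\leq h$. We cannot have $u\equiv h$. Indeed, for $p\in K$ the solution $u-p\cdot x$ would then be nonnegative and vanish at $0$, so it would vanish identically by the Harnack inequality. Hence there is $e_0\in\Sp^{n-1}$ such that $u$ does not belong to
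\[
X'=\{v\in X:\ v(te_0)=th(e_0)\text{ for all }t\geq0\}.
\]
Since $X'$ is compact and invariant, it is empty.

If some $v\in X$ had $v(e_0)=h(e_0)$, then (\ref{supp}) would give $v(te_0)=th(e_0)$ for $0\leq t\leq1$, and any limit of $v_R$ as $R\to0$ would lie in $X'$. Therefore $\max_{v\in X}v(e_0)=h(e_0)-4\eta$ for some $\eta>0$. Let $G=\{e\in\Sp^{n-1}:|e-e_0|<\eta\}$. As $h$ and the functions in $X$ have Lipschitz constant at most $1$,
\begin{equation}
u(te)\leq(h(e)-2\eta)\,t\quad\text{for all }e\in G,\ t\geq0. \label{drop}
\end{equation}

\textbf{Step 2.} We show that $\nabla u$ is often close to each supporting plane of $K$ with normal in $G$. For $e\in G$ and $0<\delta<\eta$ let
\[
Z=Z(e,\delta)=\{x:\ \nabla u(x)\text{ exists and }e\cdot\nabla u(x)\geq h(e)-2\delta\}.
\]
Let $N=1+2/\eta$ and $d_j(Z)=|Z\cap B_{2^jN}|/|B_{2^jN}|$. We claim that
\begin{equation}
\liminf_{k\to\infty}\frac1k\sum_{j=1}^kd_j(Z)\geq c_0, \label{dens}
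\end{equation}
where $c_0>0$ depends only on $n$, $\lambda$ and $\eta$.

Put $\sigma=h(e)-\delta$. By (\ref{drop}),
\[
u(x+te)-u(x)-\sigma t\leq2|x|-\eta t\quad\text{for }t\geq0.
\]
Let $w(x)$ be the supremum of the left side over $t\geq0$. Then $0\leq w\leq2|x|$, and for $x\in B_R$ only $t\leq2R/\eta$ matters. By Lemma \ref{sun} with $E=\{e\}$, $U=B_R$ and $T=2R/\eta$, the function $w$ is a subsolution in $\R^n$. It is not identically zero, because $\sigma<h(e)=\sup e\cdot\nabla u$.

On almost every line parallel to $e$, $\nabla u$ exists almost everywhere. If $x\in B_R$ lies on such a line and $w(x)>0$, then
\[
\int_0^t\left(h(e)-e\cdot\nabla u(x+se)\right)ds<\delta t
\]
for some $t\in(0,2R/\eta]$. The integrand is nonnegative, and it exceeds $2\delta$ outside $Z$. So at least half of the segment $[x,x+te]$ lies in $Z\cap B_{NR}$. The weak type $(1,1)$ inequality for the maximal function on each line and Fubini's theorem give
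\[
|\{w>0\}\cap B_R|\leq C|Z\cap B_{NR}|.
\]
Let $m_j=\sup_{B_{2^j}}w\leq2^{j+1}$. By (a), $m_{j-1}\leq C_1d_j(Z)m_j$, where $C_1=C_1(n,\lambda,\eta)$. Choose $i$ with $m_i>0$. Then
\[
\frac1k\sum_{j=i+1}^{i+k}d_j(Z)\geq\Big(\prod_{j=i+1}^{i+k}d_j(Z)\Big)^{1/k}\geq\frac1{C_1}\left(\frac{m_i}{2^{i+k+1}}\right)^{1/k},
\]
and (\ref{dens}) follows with $c_0=1/(2C_1)$.

\textbf{Step 3.} We show that $K$ has a vertex. The convex homogeneous function $h$ is differentiable at a dense set of points $e\in G$. For such $e$, the point $p(e)=\nabla h(e)$ is the only one in $K$ with $p\cdot e=h(e)$, so the caps $\{p\in K:p\cdot e\geq h(e)-2\delta\}$ shrink to $p(e)$ as $\delta\to0$. If $p(e^1),\dots,p(e^l)$ are distinct, then the sets $Z(e^1,\delta),\dots,Z(e^l,\delta)$ are disjoint for small $\delta$, and (\ref{dens}) gives $lc_0\leq1$. Thus $p(e)$ takes finitely many values, and $G$ is covered by finitely many closed sets of the form $\{e:h(e)=p\cdot e\}$. One of them contains an open subset of $G$. So there are $p\in K$, $e\in G$ and $\kappa\in(0,1)$ with
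\begin{equation}
h(z)=p\cdot z\quad\text{for }|z-e|\leq\kappa. \label{vertex}
\end{equation}

\textbf{Step 4.} Take this $e$. By (\ref{dens}) with $\delta=1/k$, for each large $k$ there is $R_k$ such that
\[
\left|\{e\cdot\nabla u_{R_k}\geq h(e)-2/k\}\cap B_1\right|\geq c_0|B_1|/2.
\]
Pass to a subsequence with $u_{R_k}\to v\in X$. The points lying in infinitely many of the above sets form a set of positive measure. By (\ref{ae}) and (\ref{supp}), $D_ev=h(e)=p\cdot e$ almost everywhere on it. By (\ref{supp}) and (\ref{vertex}), $g=v-p\cdot x$ is nondecreasing in every direction $z$ with $|z+e|\leq\kappa$. Lemma \ref{cone}, with $-e$ in place of $e$, shows that $g$ is constant. So $v$ is linear, which was excluded in Step 1.
\end{proof}

Theorem \ref{main} now follows by compactness and iteration.

\begin{proof}[Proof of Theorem \ref{main}]
First, there is $\rho\in(0,1/2)$ such that every $u\in\A(B_1)$ with $|u|\leq1$ satisfies $|u-\ell|\leq\rho/4$ in $B_\rho$ for some affine $\ell$. Otherwise, let $u_k$ be a counterexample for $\rho=1/k$. By Lemma \ref{lip}, the functions $k(u_k(x/k)-u_k(0))$ are uniformly Lipschitz in $B_{k/2}$. A subsequence converges locally uniformly to a function in $\A(\R^n)$ with bounded gradient. The limit is affine by Lemma \ref{liou}, and this contradicts the choice of $u_k$ for large $k$.

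Next, there is $\varepsilon\in(0,1)$ such that every solution $u$ in $B_1$ with
\begin{equation}
|u|\leq1,\qquad\mu_2(D^2u)+\varepsilon\mu_n(D^2u)\geq-\varepsilon \label{norm}
\end{equation}
satisfies $|u-\ell|\leq\rho/2$ in $B_\rho$ for some affine $\ell$. Indeed, by the H\"older estimate and stability, counterexamples with $\varepsilon\to0$ would have a subsequence converging locally uniformly to a function in $\A(B_1)$ bounded by $1$. This contradicts the choice of $\rho$.

Since $2\rho<1$, the solution $2\rho^{-1}(u-\ell)(\rho x)$ satisfies (\ref{norm}) again. Define $\alpha\in(0,1)$ by $\rho^\alpha=1/2$. By iteration we obtain affine functions $\ell_k$ with
\[
|u-\ell_k|\leq\rho^{k(1+\alpha)}\quad\text{in }B_{\rho^k},\qquad k\geq0,
\]
where $\ell_0=0$. They converge to an affine $\ell_\infty$, with coefficients bounded by $C$, such that $|u-\ell_\infty|\leq C|x|^{1+\alpha}$ in $B_1$.

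For $u\not\equiv0$ as in (2), apply this to $u(x_0+x/2)/(\|u\|_{L^\infty(B_1)}+L/\varepsilon)$ for every $x_0\in B_{1/2}$. The resulting uniform expansions at all points of $B_{1/2}$ give (2). For $u$ as in (1), we rescale (2) with $L=0$ and find
\[
[\nabla u]_{C^\alpha(B_{R/2})}\leq CR^{-1-\alpha}\|u\|_{L^\infty(B_R)}\to0\quad\text{as }R\to\infty.
\]
Hence $\nabla u$ is constant.
\end{proof}

\section{\textbf{The Homogeneous Case}}

In this section $n\geq3$, and $F$ stands for either $\M^+$ or $\mu_2+\varepsilon\mu_n$ with $\varepsilon\geq0$. In both cases $F$ is continuous, nondecreasing and positively homogeneous, and $F(e\otimes e-I)<0$ for every unit vector $e$.

\begin{lemma}\label{remove}
Let $u$ be continuous in $B_1$ with $|u(x)|\leq C|x|$. If $F(D^2u)\geq0$ in $B_1\setminus\{0\}$, then $F(D^2u)\geq0$ in $B_1$.
\end{lemma}

\begin{proof}
Otherwise there is a quadratic polynomial $P$, with Hessian $M$, such that $F(M)<0$, $P(0)=0$ and $u<P$ in some $\overline{B_r}\setminus\{0\}$. For $\beta=1$ we have
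\[
F\big((1-t)M+t\left((2-\beta)e\otimes e-I\right)\big)<0\quad\text{for all }t\in[0,1],\ e\in\Sp^{n-1}.
\]
By compactness the same holds for some $\beta\in(0,1)$. The Hessian of $-|x|^\beta$ is a positive multiple of $(2-\beta)e\otimes e-I$ with $e=x/|x|$. Hence $F(D^2(P-\tau|x|^\beta))<0$ for all $x\neq0$ and $\tau>0$. For small $\tau$, the function $u-P+\tau|x|^\beta$ is negative on $\partial B_r$, zero at the origin, and positive at all other points close to the origin. So it has an interior maximum away from the origin, a contradiction.
\end{proof}

We use the Bony--Lions principle \cite{Li} in this form. If a $W^{2,m}_{loc}$ function $f$ of $m$ variables has a local maximum at $x_0$, then for each $\gamma>0$ we have $D^2f\leq\gamma I$ on a subset of positive measure of every neighborhood of $x_0$.

\begin{lemma}\label{test}
Let $u$ be continuous and homogeneous of order one in $\R^n\setminus\{0\}$.

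(1) If $n=3$ and $u$ is a subsolution, then $\mu_2(D^2u)\geq0$ in $\R^3\setminus\{0\}$.

(2) If $u\in W^{2,n-1}_{loc}(\R^n\setminus\{0\})$ and $F(D^2u)\geq0$ almost everywhere, then $F(D^2u)\geq0$ in $\R^n\setminus\{0\}$ in the viscosity sense.
\end{lemma}

\begin{proof}
Let $\varphi$ touch $u$ from above at $x_0\neq0$, and let $\gamma>0$. Take a quadratic polynomial $P$ which touches $u$ from above at $x_0$ and has $D^2P=D^2\varphi(x_0)+\gamma I$. Since $u$ is linear along rays, $x_0\cdot D^2\varphi(x_0)x_0\geq0$. So $t\mapsto P(tx_0)/t$ has a local minimum at $t=1$, with second derivative $x_0\cdot D^2P\,x_0>0$. For $x$ near $x_0$, let $\psi(x)$ be the minimum of $P(tx)/t$ over a small fixed interval around $t=1$. By the implicit function theorem $\psi$ is smooth. Moreover $\psi(sx)=s\psi(x)$ for $s$ near $1$, and $u\leq\psi\leq P$ with equality at $x_0$. Therefore
\begin{equation}
D^2\psi(x_0)\,x_0=0,\qquad D^2\psi(x_0)\leq D^2\varphi(x_0)+\gamma I. \label{psi}
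\end{equation}

In case (1), $D^2\psi(x_0)$ has a zero eigenvalue and $\M^+(D^2\psi(x_0))\geq0$, so the other two eigenvalues are not both negative. By (\ref{psi}), $\mu_2(D^2\varphi(x_0))\geq-\gamma$.

In case (2), homogeneity shows that the restriction of $u-\psi$ to the hyperplane $x_0+x_0^\perp$ is in $W^{2,n-1}$ near $x_0$. It has a local maximum there, and we apply the Bony--Lions principle with $m=n-1$. Since $D^2(u-\psi)(x)$ is homogeneous of order $-1$ and annihilates $x$, we get $D^2(u-\psi)\leq C\gamma I$ on sets of positive $n$-dimensional measure arbitrarily close to $x_0$, with $C$ independent of $\gamma$. By (\ref{psi}), $F(D^2\varphi(x_0)+(C+2)\gamma I)\geq0$.

In both cases we conclude by letting $\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hom}]
A homogeneous function in $W^{2,n-1}_{loc}(\R^n\setminus\{0\})$ is continuous there, by the Sobolev embedding on $\Sp^{n-1}$. By Lemma \ref{test}, in every case of the corollary $u$ and $-u$ are subsolutions and $u$ satisfies (\ref{ind}) in $\R^n\setminus\{0\}$. Since $|u|\leq C|x|$, Lemma \ref{remove} extends these three inequalities to $\R^n$. Theorem \ref{main}(1) shows that $u$ is linear.
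\end{proof}

For Theorem \ref{example} we need a homogeneous order one function which has a direction of convexity everywhere and is a saddle on more than a hemisphere.

\begin{lemma}\label{half}
There are $c>0$ and a homogeneous order one function $g\in C^{1,1}_{loc}(\R^3\setminus\{0\})$ such that, almost everywhere on $\Sp^2$,
\[
\mu_3(D^2g)\geq c,\qquad\mu_2(D^2g)\geq0,\qquad\text{and}\quad\mu_1(D^2g)\leq-c\ \text{ if }x_3\geq-c.
\]
\end{lemma}

\begin{proof}
We start from the support function of Enneper's surface,
\[
g_0(x)=(x_1^2-x_2^2)\,\frac{2|x|+x_3}{2(|x|+x_3)^2},
\]
which is smooth off the nonpositive $x_3$-axis. Let $Q=1+a^2+b^2$ and
\[
\nu=\frac{(2a,\,2b,\,1-a^2-b^2)}{Q},\qquad Y=\frac32\Big(a-\frac{a^3}3+ab^2,\ -b+\frac{b^3}3-a^2b,\ b^2-a^2\Big).
\]
Then $g_0(\nu)=Y\cdot\nu$, $Y_a=\frac34Q^2\nu_a$ and $Y_b=-\frac34Q^2\nu_b$. Hence $\nabla g_0(\nu)=Y$, and on $\Sp^2$ the eigenvalues of $D^2g_0$ are $0$ and $\pm3/(1+x_3)^2$.

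We now remove the singularity. For $y\in\R^2$ and $\gamma>0$ let
\[
f_0(y)=g_0(y,-\gamma),\qquad f_1(y)=1+\gamma y_1^2-2y_2^2,\qquad d=f_0-f_1.
\]
As $\gamma\to0$, $d$ tends to $(|y|-1)(1+2y_2^2/|y|)$ in $C^1$ on the annulus $1/2\leq|y|\leq2$. So we can fix $\gamma$ such that, for all small $\delta>0$, we have $d<-\delta$ on $|y|=1/2$, $d>\delta$ on $|y|=2$, and $|\nabla d|\geq1/2$ at the points of the annulus where $|d|\leq\delta$. Let $\chi(s)$ be $0$ for $s\leq-\delta$, $(s+\delta)^2/(4\delta)$ for $|s|\leq\delta$, and $s$ for $s\geq\delta$. Define $f=f_1+\chi(d)$ on the annulus, $f=f_1$ inside it, and $f=f_0$ outside it. Then $f\in C^{1,1}_{loc}(\R^2)$. On the part of the annulus where $|d|<\delta$,
\[
D^2f=D^2f_1+\chi'(d)D^2d+\frac1{2\delta}\nabla d\otimes\nabla d.
\]
We fix $\delta$ so small that this matrix has an eigenvalue at least $1$. Near almost every other point, $f$ coincides with $f_0$ or with $f_1$, and $D_{11}f_1=2\gamma>0$.

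For $x_3<0$ let $g$ be the homogeneous order one function with $g(y,-\gamma)=f(y)$, and for $x_3\geq0$ let $g=g_0$. On $\Sp^2$, $g$ agrees with $g_0$ outside a compact subset of the open lower hemisphere. This gives the bound on $\mu_1$, and the previous paragraph gives the bound on $\mu_3$. Finally $\mu_2\geq0$, because $0$ is an eigenvalue and $\mu_3>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $v=g+\tau x_3\log|x|$, with $g$ from Lemma \ref{half} and $\tau>0$. Differentiating twice along rays, we get $x\cdot D^2v\,x=\tau x_3$. So $\mu_1(D^2v)\leq-c\tau$ on the part of $\Sp^2$ where $x_3<-c$. Also $|D^2v-D^2g|\leq C\tau$ on $\Sp^2$. Hence we can fix $\tau=\tau(\varepsilon)$ so small that, almost everywhere on $\Sp^2$,
\begin{equation}
\mu_1(D^2v)\leq-c\tau,\qquad\mu_3(D^2v)\geq\frac c2,\qquad\mu_2(D^2v)+\varepsilon\mu_3(D^2v)\geq\frac{\varepsilon c}4. \label{log}
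\end{equation}
For $\beta\neq1$ consider the homogeneous order $\beta$ function
\[
u=|x|^{\beta-1}\Big(g+\frac{\tau x_3}{\beta-1}\Big)=|x|^{\beta-1}g+\tau x_3\,\frac{|x|^{\beta-1}-1}{\beta-1}+\frac{\tau x_3}{\beta-1}.
\]
The last term is linear, so $D^2u\to D^2v$ in $L^\infty(\Sp^2)$ as $\beta\to1$. Choose $\delta_0\in(0,1/2)$ such that, for $0<|\beta-1|<\delta_0$, the function $u$ changes sign, and $D^2u$ is uniformly bounded on $\Sp^2$ and satisfies (\ref{log}) with the right sides halved.

By homogeneity, $u$ then satisfies (\ref{ind}) and
\[
\M^-(D^2u)\leq0\leq\M^+(D^2u)
\]
almost everywhere, with $\lambda$ independent of $\beta$. A pointwise convex combination of the matrices realizing $\M^\pm(D^2u)$ gives measurable coefficients for which (\ref{ND}) holds almost everywhere. Since $\beta>1/2$, we have $u\in W^{2,2}_{loc}(\R^3)$.

It remains to check the inequalities in the viscosity sense. Away from the origin they follow from the Bony--Lions principle, as $u$ is locally $C^{1,1}$. For $\beta>1$ they extend to the origin by Lemma \ref{remove}. For $\beta<1$ no $C^2$ function touches $u$ at the origin from either side, because $u$ changes sign and has order less than one. So $u$ is a solution satisfying (\ref{ind}) in all of $\R^3$.
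\end{proof}

\end{document}
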